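\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\bH}{\mathbf H}
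\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}

\begin{document}

\title[Hydrodynamics of the Kob-Andersen model]{Hydrodynamic limit of the Kob-Andersen model\\ with hard constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kob-Andersen lattice gas on the torus of side $N$, in any dimension $d\ge 2$ and for any facilitation parameter $2\le k\le d$. The initial law is a product measure with a H\"older continuous density profile taking values in $(0,1)$. We prove that under diffusive scaling the density follows the equation $\partial_tu=\operatorname{div}(D(u)\nabla u)$, where $D$ is the Green-Kubo coefficient. The constraints are not softened, and no smallness is required of the density or of its gradient. The convergence holds uniformly in space and time, down to boxes of polylogarithmic size. To our knowledge this is the first hydrodynamic limit for a cooperative kinetically constrained lattice gas. The main step is to show that the dynamics does not build jammed structures, which can stop the flow at a negligible entropy cost. This follows from a large-scale regularity estimate for local relative entropies, combined with canonical paths and with a version of Varadhan's theorem on closed forms for degenerate rates.
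\end{abstract}

\maketitle

{\sl MSC 2020 subject classifications}: 60K35, 82C22, 35B27

{\sl Keywords}: kinetically constrained lattice gases, hydrodynamic limit, non-gradient systems, large-scale regularity

\section{Introduction}

A kinetically constrained lattice gas (KCLG) is an exclusion process in which a particle may jump only when there are enough vacancies around it. The rule does not look at the two sites being exchanged, so every Bernoulli product measure is reversible and the statics is trivial. The dynamics is not: rates can vanish, some configurations are frozen forever, and motion at high density is extremely slow. For this reason KCLG are used in physics as models of caging near the glass transition (see \cite{RS,HT}).

The best known example is the model of Kob and Andersen \cite{KA}. In the KA-$k$f model on $\bbZ^d$, $2\le k\le d$, a particle needs at least $k$ empty neighbours both before and after its jump. The case of \cite{KA} is $d=k=3$. These models are \emph{cooperative}: no finite group of vacancies can travel through an otherwise full lattice.

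At equilibrium the KA model is known to be diffusive at every density. Toninelli, Biroli and Fisher \cite{TBF} proved ergodicity, and polynomial decay of correlations was obtained in \cite{CMRT}. A tagged particle converges to a non-degenerate Brownian motion \cite{BlT,ES}. Martinelli, Shapira and Toninelli \cite{MST} showed that the relaxation time in a box of side $L$ with boundary sources is of order $L^2$. Among the problems that they left open is the hydrodynamic limit, that is, the macroscopic evolution of the density away from equilibrium. In the physics literature this evolution is modelled by a nonlinear diffusion equation \cite{TS,AKM}.

Rigorous results on this problem require a simpler model or a modified dynamics. Gon\c calves, Landim and Toninelli \cite{GLT} derived the porous medium equation for a KCLG which is non-cooperative and of gradient type, and they asked for an extension to cooperative non-gradient models. The work closest to ours is by Shapira \cite{Sh}. He considers a \emph{soft} KA model, in which the forbidden jumps occur at a rate $\epsilon>0$, so that the non-gradient theory of \cite{Var,Qua,FUY,VY} applies. He shows that its diffusion coefficient converges to a strictly positive limit $D$ as $\epsilon\to0$, estimates $D$ at high density, and deduces a hydrodynamic limit when $\epsilon$ vanishes slowly enough with the size of the system. This leaves open the KA model itself, that is $\epsilon=0$.

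For $\epsilon=0$ there is a real obstruction. Two adjacent hyperplanes full of particles form a wall which never moves and which no particle can cross. On a torus of side $N$ such a wall has an entropy cost of order $N^{d-1}$. The entropy method \cite{GPV} and the relative entropy method \cite{Yau} do not see changes of the initial law of entropy $o(N^d)$, so their usual conclusions are false for the KA model (Remark \ref{rem:walls}). One has to show, at a much finer precision, that large and almost frozen structures are not created along the way.

Here we prove the hydrodynamic limit with hard constraints for all $2\le k\le d$ (Theorem \ref{thm:main}). We call a configuration good if, on every segment of a certain mesoscopic length, the forbidden exchanges can be simulated by legal ones at a bounded average cost. The proof has two parts, and the second one uses the first at every scale.

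First we prove Fick's law for as long as the configuration stays good. This is done at any scale between the mesoscopic and the macroscopic one, for perturbations of very small amplitude, and for the process conditioned on an arbitrary event which is not too unlikely. The argument is a two-scale compactness argument in the sense of \cite{Ngu,All} (see \cite{Fag} for its use with exclusion processes in random media). The limit is identified by extending Varadhan's theorem on closed forms \cite{Var} to the KA rates.

Then we show that the configuration does stay good. Suppose that it first becomes bad at a given place and time with probability at least $e^{-\log^2N}$, and condition on this event. We follow the relative entropy of the conditioned process in smaller and smaller parabolic cylinders around that point. By Fick's law and the smoothness of solutions of the heat equation, the entropy per site decreases by a constant factor at each step. In the end the total entropy of a mesoscopic box is at most a power of $\log N$, which is too little for the box to be bad. This scheme is the compactness method of Avellaneda and Lin \cite{AL} from homogenization theory (see also \cite{AKM}). The role of the Caccioppoli inequality is played by a local entropy production bound of the kind introduced by Fritz \cite{Fr}. Related $L^2$ estimates for particle systems appear in \cite{JLQY,GGM,FGW}.

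The paper is organised as follows. Section \ref{sec:model} contains the notation and the main result. Section \ref{sec:eq} collects the equilibrium estimates, including all the combinatorics of the model. In Section \ref{sec:cond} we study the conditioned process and prove Fick's law. In Section \ref{sec:proof} we carry out the iteration over scales and conclude. Section \ref{sec:concl} lists some open questions.

\section{The Kob-Andersen model and the main result}\label{sec:model}

Fix $2\le k\le d$. Let $\bbT_N=(\bbZ/N\bbZ)^d$ and $\bbT^d=(\bbR/\bbZ)^d$. A configuration $\eta$ on $\bbT_N$ or on $\bbZ^d$ gives each site $x$ the value $\eta_x=1$ (occupied) or $\eta_x=0$ (empty). Distances are measured in the supremum norm. We write $\La_n$ for the ball of radius $n$ around the origin and $V^{[n]}$ for the set of sites within distance $n$ of $V$. The density of $\eta$ in a finite set $B$ is $\bar\eta_B=|B|^{-1}\sum_{x\in B}\eta_x$. Translations act by $\tau_xF(\eta)=F(\eta_{x+\cdot})$.

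A \emph{bond} is an unordered pair $b$ of nearest neighbours, and $b_i=\{0,e_i\}$. We denote by $\bar b$ the set formed by $b$ and the nearest neighbours of its endpoints. The constraint is
\[
c_b(\eta)=\begin{cases}1&\text{if each endpoint of $b$ has at least $k-1$ empty neighbours outside $b$,}\\0&\text{otherwise.}\end{cases}
\]
Let $\eta^{xy}$ be $\eta$ with the values at $x$ and $y$ exchanged, and $\nabla_{xy}g(\eta)=g(\eta^{xy})-g(\eta)$. For a bond $b=\{x,y\}$ we write $\eta^b$ and $\nabla_b$. The KA-$k$f model is the Markov process $(\eta(t))_{t\ge0}$ on $\{0,1\}^{\bbT_N}$ with generator
\[
\cL g=\sum_bc_b\nabla_bg .
\]
It is reversible for the Bernoulli product measure $\mu_\rho$ of any particle density $\rho$.

The Green-Kubo diffusion coefficient is
\begin{equation}\label{eq:D}
D(\rho)=\frac1{2\rho(1-\rho)}\inf_F\sum_{i=1}^d\mu_\rho\Big(c_{b_i}\Big(\delta_{i1}(\eta_0-\eta_{e_1})+\sum_{x\in\bbZ^d}\nabla_{b_i}\tau_xF\Big)^2\Big),
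\end{equation}
where $F$ runs over the local functions on $\{0,1\}^{\bbZ^d}$. It coincides with the limit coefficient of \cite{Sh}, because the infima over $\epsilon$ and over $F$ commute. The function $D$ is upper semicontinuous and $D\le1$. It is bounded away from zero on compact subsets of $(0,1)$, by \cite{Sh} or by Remark \ref{rem:Dpos} below. We shall need no further regularity of $D$.

Let $\Phi(\rho)=\int_0^\rho D$. A \emph{weak solution} of
\begin{equation}\label{eq:pde}
\partial_tu=\operatorname{div}(D(u)\nabla u)=\Delta\Phi(u),\qquad u(0,\cdot)=u_0,
\end{equation}
is a measurable function $u:[0,T]\times\bbT^d\to[0,1]$ such that $\int(u(t)-u_0)\psi=\int_0^t\!\int\Phi(u)\Delta\psi$ for all $t\le T$ and all smooth $\psi$. There is at most one, since for two of them
\[
\frac{d}{dt}\|u-u'\|_{H^{-1}}^2=-2\int(u-u')(\Phi(u)-\Phi(u'))\le0 .
\]
If $u_0:\bbT^d\to(0,1)$ is H\"older continuous, then the weak solution exists, takes values in $[\min u_0,\max u_0]$ and is H\"older continuous on $[0,T]\times\bbT^d$. This is classical. One mollifies $D$ and $u_0$ and passes to the limit using the maximum principle and the De Giorgi-Nash estimate \cite[Chapter III, \S10]{LSU}.

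We denote by $\bbP$ the law of the KA-$k$f process on $\bbT_N$ whose initial occupation variables are independent, with $\bbP(\eta_x(0)=1)=u_0(x/N)$.

\begin{maintheorem}\label{thm:main}
Let $2\le k\le d$ and $T>0$. Let $u_0:\bbT^d\to(0,1)$ be H\"older continuous, and let $u$ be the weak solution of \eqref{eq:pde}. Set $m_N=\lceil\log^3N\rceil$. Then for every local function $F$, every $\eps>0$ and all $N$ large enough,
\begin{equation}\label{eq:main}
\bbP\bigg(\sup_{t\le T}\,\max_{z\in\bbT_N}\Big|\frac1{|\La_{m_N}|}\sum_{x\in z+\La_{m_N}}\tau_xF\big(\eta(tN^2)\big)-\mu_{u(t,z/N)}(F)\Big|>\eps\bigg)\le e^{-\frac12\log^2N}.
\end{equation}
In particular, for every continuous $\psi:\bbT^d\to\bbR$,
\[
\sup_{t\le T}\Big|\frac1{N^d}\sum_{x\in\bbT_N}\psi(x/N)\,\eta_x(tN^2)-\int_{\bbT^d}\psi(\xi)u(t,\xi)\,d\xi\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{maintheorem}

\begin{remark}\label{rem:walls}
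The conclusion fails for general initial laws whose relative entropy with respect to the product measure is $O(N^{d-1})$. Indeed, condition all the sites with $x_1\in\{0,1,\lfloor N/2\rfloor,\lfloor N/2\rfloor+1\}$ to be occupied. Each of these particles has at most one empty neighbour, so none of them ever moves. The mass in each half of the torus is then conserved, which in general is not the case for \eqref{eq:pde}.
\end{remark}

From now on $u_0$ and $T$ are fixed. We choose $\delta>0$ such that $4\delta\le u_0\le1-4\delta$ and we set $I=[\delta,1-\delta]$. We let $\alpha\in(0,1]$ be a H\"older exponent of $u$ on $[0,T]\times\bbT^d$. Unless stated otherwise, $C$ and $c$ are positive constants which depend only on $d,k,u_0,T$ and may change from line to line.

\section{Equilibrium estimates}\label{sec:eq}

In this section we work on $\bbZ^d$ and write $\mu=\mu_\rho$. All estimates are uniform in $\rho\in I$. The main results are Proposition \ref{prop:cost}, which bounds the cost of simulating a forbidden exchange, and Proposition \ref{prop:forms}, which will identify the diffusion coefficient.

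\subsection{Frameable boxes}

Frameable configurations were introduced in \cite{TBF} and are the basic tool of \cite{BlT,MST}. We use a slightly different frame, for which the facts that we need have a short proof. In this subsection we also allow $k=1$, where there is no constraint.

\begin{definition}[Frameable boxes]
Let $1\le k\le d$ and let $B\subset\bbZ^d$ be a box with all sides at least $2$. The exchange at a bond $b\subset B$ is \emph{legal in $B$} if each endpoint of $b$ has at least $k-1$ empty neighbours in $B\setminus b$. The box is \emph{framed} if all its faces are empty. It is \emph{$(d,k)$-frameable} if it can be made framed by exchanges legal in $B$.
\end{definition}

\begin{lemma}\label{lem:frame}
Let $1\le k\le d$.
\begin{enumerate}[(a)]
\item Two framed configurations of $B$ with the same number of particles are connected by exchanges legal in $B$.
\item For all $A,p\ge1$ there is $C_{A,p}$ such that a box with all sides in $[n,n^A]$ fails to be $(d,k)$-frameable with $\mu$-probability at most $C_{A,p}\,n^{-p}$.
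\end{enumerate}
\end{lemma}

\begin{proof}
For $k=1$ part (a) is clear. Part (b) follows from Hoeffding's inequality, since the faces contain at most $2d|B|/n$ sites. Let $k\ge2$ and assume the lemma for $(d-1,k-1)$. A \emph{layer} of a box is a slice orthogonal to a coordinate axis, seen as a $(d-1)$-dimensional box. Let $P,P'$ be adjacent layers with $P$ empty. We use two facts.
\begin{enumerate}[(i)]
\item An exchange which is legal in $P'$ for $(d-1,k-1)$ is legal in $P\cup P'$ for $(d,k)$.
\item If $P'$ is framed, the contents of $P$ and $P'$ can be swapped by exchanges legal in $P\cup P'$.
\end{enumerate}
The first is immediate. For the second, move the particles of $P'$ to the facing sites of $P$, in increasing lexicographic order. When a particle jumps from $x\in P'$ to $y\in P$, the sites $x-e_j$ and $y+e_j$ are empty for each of the $d-1\ge k-1$ directions $e_j$ parallel to $P$. These sites belong to $P\cup P'$ because $x$ is not on a face of $P'$.

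(a) It is enough to perform, in a framed box, the exchange at a bond $b$ which does not meet the faces. Slice $B$ into layers parallel to $b$. All of them are framed and the first one is empty. By (ii) we bring the empty layer next to the layer of $b$. By (i) and the induction hypothesis we perform the exchange. Then we move the empty layer back.

(b) Let $B'$ be a frameable box, and let $P'$ be a $(d-1,k-1)$-frameable layer attached to a face $P$ of $B'$. Then the box $B'\cup P'$ is frameable: frame $B'$, frame $P'$ using (i), and swap $P$ and $P'$ using (ii).

A cube of side $j+1$ is obtained from a cube of side $j$ by attaching $d$ layers with sides in $\{j,j+1\}$. Choose $j_0$ so large that, with probability at least $1/2$, all the layers attached for $j\ge j_0$ are frameable. Requiring in addition that the initial cube of side $j_0$ is empty, we see that a cube of any side is frameable with probability at least $c_0=\delta^{j_0^d}/2$.

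Let now $B$ have sides in $[n,n^A]$, and let $n'=\lfloor\sqrt n\rfloor$. The box $B$ contains $n'$ disjoint cubes of side $n'$, and one of them is frameable except with probability $(1-c_0)^{n'}$. By induction and a union bound, all $(d-1)$-dimensional boxes in $B$ with sides at least $n'$ are frameable, except with a probability smaller than any power of $n$. On these two events we can grow the frameable cube to $B$, one layer at a time.
\end{proof}

\subsection{The cost of a forbidden exchange}

Set
\[
\cE_b(g)=\mu\big(c_b(\nabla_bg)^2\big).
\]
Lemma \ref{lem:frame} simulates an exchange inside a cube of side $n$ at a cost $e^{Cn^d}$. This is far larger than the inverse of the probability of failure, whereas we need a cost with finite moments. To gain probability we make many independent attempts. In each of them the surroundings of the bond, whatever they are, are temporarily replaced by typical material brought from far away.

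\begin{proposition}\label{prop:cost}
There are random variables $r_b$ with values in $\{1,2,\dots,\infty\}$, satisfying $r_{b+x}=\tau_xr_b$, such that for every integer $j\ge1$:
\begin{enumerate}[(a)]
\item the event $\{r_b\le j\}$ depends only on the sites of $b^{[j]}$;
\item $\mu(r_b>j)\le C\exp(-c\log^{10}j)$;
\item for every local function $g$,
\[
\mu\big(\one_{\{r_b=j\}}(\nabla_bg)^2\big)\le j\sum_{b':\ \bar b'\subset b^{[j]}}\cE_{b'}(g).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $b=\{0,-e\}$, where $e$ is a basis vector. Intervals are intervals of integers. Fix a large $n$, and let $Q_x=x+(-n,0]^d$ be the cube of side $n$ with top corner $x$. For each of the $n^{10d}$ values $m\in\{n,2n,\dots,n^{10d+1}\}$ set
\[
V=(-m,0]^d,\qquad S_m=\Big((-m-n,0]^d\setminus V\Big)\cup\Big((-m-n,-m]\times[1,m^d]\times(-n,0]^{d-2}\Big).
\]
Thus $S_m$ is a shell with a long tube attached, and the sets $S_m$ are pairwise disjoint. Put a label on each site, and let the labels move with the exchanges. Call a label \emph{foreign} if it starts outside $S_m$.

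\begin{claim}
For each $m$ there is a deterministic sequence of bonds $\beta_1,\dots,\beta_M$, with $M\le n^C$, such that the corresponding transpositions have as product the transposition of $b$. Moreover each $\beta_t$ is contained in a cube $Q^t\subset\La_{n^C}$ of side $n$ which carries at most two foreign labels at step $t$.
\end{claim}

\begin{proof}[Proof of the claim]
List the sites of $V\setminus b$ in increasing lexicographic order as $v_1,v_2,\dots$, and let $y_i=(-m,m^d+1-i,0,\dots,0)$. In stage $i$ we swap the labels at $v_i$ and $y_i$. At the start of this stage the set
\[
W_i=\big(S_m\setminus\{y_1,\dots,y_{i-1}\}\big)\cup\{v_1,\dots,v_i\}
\]
carries exactly one foreign label, the one at $v_i$. Join $v_i$ to $y_i$ by the path which first lowers the first coordinate to $-m$, then raises the other coordinates to $0$, and finally follows the direction $e_2$.

For every $x$ on this path we have $Q_x\subset W_i$. Indeed, $Q_x\subset S_m\cup V$, and $Q_x$ contains no $y_{i'}$ with $i'<i$. Moreover a site of $Q_x\cap V$ is at most $v_i$ in each coordinate, so it is one of $v_1,\dots,v_i$. Each bond of the path lies in $Q_x$, where $x$ is its larger endpoint. We swap the labels at $v_i$ and $y_i$ by exchanging along the path and back, which restores all other labels. All these exchanges take place in $W_i$.

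After the last stage the only foreign labels in $Q_0\subset V$ are the two on $b$. We exchange them, and then undo all the stages in reverse order.
\end{proof}

For a configuration $\eta$ let $\eta^{(0)}=\eta$ and $\eta^{(t)}=(\eta^{(t-1)})^{\beta_t}$. Let $A_{n,m}$ be the event that, whatever the values of $\eta$ outside $S_m$, the cube $Q^t$ is frameable for both $\eta^{(t-1)}$ and $\eta^{(t)}$, for all $t$. This event depends only on $S_m$. For fixed $t$, the configuration in $Q^t$ consists of independent Bernoulli variables coming from $S_m$ and of at most two other values. Allowing these two values to be arbitrary increases the probability of not being frameable by a factor at most $\delta^{-2}$. By Lemma \ref{lem:frame}(b), $\mu(A_{n,m}^c)\le1/2$ for all $n\ge n_0$. By independence, $A_n=\bigcup_mA_{n,m}$ satisfies
\begin{equation}\label{eq:An}
\mu(A_n^c)\le2^{-n^{10d}}.
\end{equation}

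On $A_{n,m}$, Lemma \ref{lem:frame}(a) joins $\eta^{(t-1)}$ to $\eta^{(t)}$ by a self-avoiding path of at most $2^{n^d}$ exchanges legal in $Q^t$. These exchanges satisfy the constraint and preserve $\mu$. A given configuration lies on such a path for at most $2^{n^d}$ choices of $\eta^{(t-1)}$. By the Cauchy-Schwarz inequality,
\[
\mu\big(\one_{A_{n,m}}(\nabla_bg)^2\big)\le M\,4^{n^d}\sum_{t=1}^M\sum_{b'\subset Q^t}\cE_{b'}(g).
\]
Sum over $m$, and let $j_n=\lceil e^{C'n^d}\rceil$ with $C'$ large enough. We find that $A_n$ depends only on $b^{[j_n]}$, and that
\[
\mu\big(\one_{A_n}(\nabla_bg)^2\big)\le j_n\sum_{\bar b'\subset b^{[j_n]}}\cE_{b'}(g).
\]
Define $r_b(\eta)=\inf\{j_n:n\ge n_0,\ \eta\in A_n\}$. Then (a) and (c) hold, and (b) follows from \eqref{eq:An}.
\end{proof}

\subsection{Good segments and long jumps}

The \emph{canonical path} $(z_0,\dots,z_n)$ from $x$ to $y$ is the shortest lattice path which adjusts the coordinates in increasing order. Exchanging along this path and back, with the last bond used only once, transforms $\eta$ into $\eta^{xy}$. The intermediate configurations are of the following type. We say that $\eta'$ is a \emph{distortion} of $\eta$ if there is a canonical path $(z_0,\dots,z_n)$, $n\ge0$, such that $\eta'_{z_i}=\eta_{z_{i+1}}$ for $i<n$ and $\eta'=\eta$ off the path, except that the values at $z_n$ and at one further site are arbitrary. Let
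\[
\hat r_b(\eta)=\sup\{r_b(\eta'):\eta'\text{ is a distortion of }\eta\}\ \ge\ r_b(\eta).
\]
The event $\{\hat r_b\le j\}$ depends only on $b^{[j+1]}$. The part of a canonical path inside a box is again a canonical path. Hence the restrictions to $b^{[j]}$ of the distortions of $\eta$ are given by at most $Cj^{3d}$ maps, and each of them sends $\mu$ to a measure of density at most $\delta^{-2}$. Therefore
\begin{equation}\label{eq:rhat}
\mu(\hat r_b>j)\le C\exp(-c\log^{10}j).
\end{equation}
Let $M_0=1+\sup_{\rho\in I}\max_i\mu_\rho(\hat r_{b_i}^{\,2d+6})<\infty$, and let $\ell$ be a large integer.

\begin{definition}[Good segments]
A \emph{segment} is a set $S$ of $\ell$ consecutive sites on a line parallel to a coordinate axis. It is \emph{regular} if $\sum_{b\subset S}\hat r_b^{\,2d+6}\le M_0\ell$. It is \emph{good} if it is regular and $2\delta\le\bar\eta_S\le1-2\delta$, and \emph{bad} otherwise.
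\end{definition}

On a regular segment $\hat r_b<\ell$ for every bond. So being regular, or good, depends only on the sites of $S^{[\ell]}$.

\begin{lemma}\label{lem:segment}
For $\rho\in I$, a segment fails to be regular with $\mu_\rho$-probability at most $C\exp(-c\log^{10}\ell)$. For $\rho\in[3\delta,1-3\delta]$ the same bound holds for the probability that it is bad.
\end{lemma}

\begin{proof}
Let $j=\lfloor\ell^{1/(8d+26)}\rfloor$. By \eqref{eq:rhat} we may replace $\hat r_b$ by $\hat r_b\one_{\{\hat r_b\le j\}}$. The terms of the sum are then bounded by $j^{2d+6}$, have mean at most $M_0-1$, and split into $Cj$ families of independent variables. Hoeffding's inequality gives the bound $Cj\exp(-c\ell/j^{4d+13})\le Cj\exp(-c\sqrt\ell)$. The condition on $\bar\eta_S$ fails with probability at most $2e^{-c\ell}$.
\end{proof}

Set
\[
\tilde\cE_b(g)=\mu\big(\one_{\{r_b\le\ell\}}\,r_b^{-d-3}(\nabla_bg)^2\big).
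\]

\begin{lemma}[Long jumps]\label{lem:long}
For every finite set $V$ and every local function $g$,
\begin{equation}\label{eq:weighted}
\sum_{b\subset V}\tilde\cE_b(g)\le C\sum_{\bar b\subset V^{[\ell]}}\cE_b(g).
\end{equation}
Moreover, let $B$ be a cube of side $m\ge\ell$ and let $\cR_B$ be the event that all segments contained in $B$ are regular. Then
\begin{equation}\label{eq:long}
\frac1{m^d}\sum_{x,y\in B}\mu\big(\one_{\cR_B}(\nabla_{xy}g)^2\big)\le Cm^2\sum_{b\subset B}\tilde\cE_b(g).
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:cost}(c) for each $j\le\ell$. Every $\cE_{b'}(g)$ receives a total coefficient at most $\sum_jj^{-d-3}\cdot j\cdot Cj^d\le C$, which proves \eqref{eq:weighted}.

For \eqref{eq:long}, let $\gamma$ be the canonical path from $x$ to $y$. Its bonds are covered by at most $Cm/\ell$ segments contained in $B$, so $\sum_{b\in\gamma}\hat r_b^{\,d+3}\le Cm$ on $\cR_B$. Let $\beta_t$ be the successive bonds used along $\gamma$ and back, and let $\zeta_t$ be the configuration just before step $t$. It is a distortion of $\eta$, and it is obtained from $\eta$ by a deterministic permutation of the sites. On $\cR_B$ the Cauchy-Schwarz inequality gives
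\[
(\nabla_{xy}g)^2(\eta)\le Cm\sum_t\Big(\one_{\{r_{\beta_t}\le\ell\}}\,r_{\beta_t}^{-d-3}(\nabla_{\beta_t}g)^2\Big)(\zeta_t).
\]
The expectation of the right side is at most $Cm\sum_{b\in\gamma}\tilde\cE_b(g)$. Finally, each bond belongs to at most $Cm^{d+1}$ canonical paths in $B$.
\end{proof}

We shall combine \eqref{eq:long} with two classical inequalities for the Bernoulli-Laplace model. Let $\pi$ be the uniform measure on the configurations of a finite set $B$ with a given number of particles. Then
\begin{equation}\label{eq:BL}
\operatorname{Var}_\pi(g)\le\frac C{|B|}\sum_{x,y\in B}\pi\big((\nabla_{xy}g)^2\big),\qquad
\operatorname{Ent}_\pi(g^2)\le\frac C{|B|}\sum_{x,y\in B}\pi\big((\nabla_{xy}g)^2\big).
\end{equation}
The first holds for any number of particles \cite{DS}. The second, due to Lee and Yau \cite{LY}, holds with $C=C(\delta)$ when the density belongs to $I$.

\subsection{Closed forms with degenerate rates}

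Fix $\rho\in I$, and let $\cF_V$ be the $\sigma$-algebra generated by the sites of $V$. A \emph{form} is a family $\omega=(\omega_b)$ of functions in $L^1(\mu)$ with $\omega_{b+x}=\tau_x\omega_b$. It is \emph{closed} if
\begin{equation}\label{eq:closed}
\sum_{t=1}^n\mu\big(\omega_{\beta_t}\one_{\{\eta_V=\zeta_{t-1}\}}\big)=0
\end{equation}
whenever $V$ is finite, $\beta_1,\dots,\beta_n$ are bonds in $V$, and $\zeta_0,\dots,\zeta_n\in\{0,1\}^V$ satisfy $\zeta_t=\zeta_{t-1}^{\beta_t}$ and $\zeta_n=\zeta_0$. Equivalently, for every finite $V$ there is a function $G$ on $\{0,1\}^V$ such that $\mu(\omega_b\,|\,\cF_V)=\nabla_bG$ for all $b\subset V$. A closed form satisfies $\omega_b(\eta^b)=-\omega_b(\eta)$. The basic examples are the \emph{exact} forms $\dd F$, with $F$ local, and the forms $\theta^1,\dots,\theta^d$:
\[
(\dd F)_b=\sum_x\nabla_b\tau_xF,\qquad\theta^i_{b_j}=\delta_{ij}(\eta_0-\eta_{e_j}).
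\]
We write $p\cdot\theta=\sum_ip_i\theta^i$, and
\[
\langle\omega,\omega'\rangle=\sum_i\mu(\omega_{b_i}\omega'_{b_i}),\qquad
\langle\omega,\omega'\rangle_c=\sum_i\mu(c_{b_i}\omega_{b_i}\omega'_{b_i}),\qquad\|\omega\|_c^2=\langle\omega,\omega\rangle_c.
\]
With $\chi=2\rho(1-\rho)$ we have
\begin{equation}\label{eq:pairings}
\langle\theta^i,\theta^j\rangle=\chi\delta_{ij},\qquad\langle\dd F,\theta^i\rangle=0,\qquad\inf_F\|p\cdot\theta+\dd F\|_c^2=\chi D(\rho)|p|^2 .
\end{equation}
The second identity holds because $\sum_x\mu((\eta_0-\eta_{e_i})\tau_xF)$ telescopes. The third follows from \eqref{eq:D}, since its left side is a quadratic form in $p$ invariant under the symmetries of the cube.

\begin{remark}\label{rem:Dpos}
Let $\omega=\theta^1+\dd F$. Proposition \ref{prop:cost}(c) gives $\mu(r_b^{-d-3}\omega_b^2)\le C\|\omega\|_c^2$. Hence $\chi=\langle\omega,\theta^1\rangle\le C\mu(r_{b_1}^{d+3})^{1/2}\|\omega\|_c$. This recovers the fact, proved in \cite{Sh}, that $D\ge c$ on $I$.
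\end{remark}

The following theorem goes back to \cite{Var,Qua}. For the exclusion process see \cite{FUY}, \cite[Appendix 3, Theorem 4.14]{KL} and \cite[Theorem 2]{BS}.

\begin{theorem*}[Varadhan's decomposition]
Let $\omega$ be a closed form with $\omega_b\in L^2(\mu)$ for all $b$. Then there are $p\in\bbR^d$ and local functions $F_n$ such that $(p\cdot\theta+\dd F_n)_b\to\omega_b$ in $L^2(\mu)$ for all $b$.
\end{theorem*}

The forms produced by the KA dynamics are known to be square integrable only where the constraint is satisfied. We treat them by repeating Varadhan's cutoff construction after a truncation. The boundary term of the construction is in $L^2(\mu)$, and the theorem above applies to it.

\begin{proposition}\label{prop:forms}
Let $\omega$ be a closed form such that $\|\omega\|_c<\infty$ and $\langle\omega,\dd F\rangle_c=0$ for all local $F$. Then
\[
\langle\omega,\theta^i\rangle_c=D(\rho)\langle\omega,\theta^i\rangle,\qquad i=1,\dots,d.
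\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $\omega$. Set $\|\varphi\|_{(b)}=\|\varphi\|_1+\|c_b\varphi\|_2$. Conditional expectation on $\cF_U$ contracts this norm when $U\supset\bar b$. By martingale convergence and translation invariance,
\begin{equation}\label{eq:mart}
\sup_b\ \sup_{U\supset b^{[j]}}\big\|\mu(\omega_b\,|\,\cF_U)-\omega_b\big\|_{(b)}\longrightarrow0\qquad\text{as }j\to\infty.
\end{equation}

\emph{Step 1: truncation.} For $L$ large let $G$ be the function on $\{0,1\}^{\La_{4L}}$ with $\nabla_bG=\mu(\omega_b\,|\,\cF_{\La_{4L}})$ and with zero mean given the number of particles. Every permutation of $\La_{4L}$ is a product of at most $CL^{d+1}$ transpositions of bonds. Averaging over permutations we get $\|G\|_1\le CL^{d+1}$. Let $G'$ be $G$ truncated at $\pm L^{d+2}$. Then $|\nabla_bG'|\le|\nabla_bG|$, and $\nabla_bG'=\nabla_bG$ outside a set of measure $C/L$. By \eqref{eq:mart} and uniform integrability,
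\begin{equation}\label{eq:trunc}
\max_{b\subset\La_{3L}}\|\nabla_bG'-\omega_b\|_{(b)}\longrightarrow0\qquad\text{as }L\to\infty.
\end{equation}

\emph{Step 2: a variance bound.} Let $G''=\mu(G'\,|\,\cF_{\La_{3L}})-\mu(G'\,|\,\bar\eta_{\La_{3L}})$. We use the first inequality in \eqref{eq:BL} and Jensen's inequality, and then Lemmas \ref{lem:segment} and \ref{lem:long} with $\ell=L$:
\[
\|G''\|_2^2\le\frac C{L^d}\sum_{x,y\in\La_{3L}}\mu\big((\nabla_{xy}G')^2\big)\le CL^2\sum_{\bar b\subset\La_{4L}}\cE_b(G')+L^Ce^{-c\log^{10}L}\le CL^{d+2}.
\]
In the last step we used $\cE_b(G')\le\|\omega\|_c^2$. Let $G_n=\mu(G''\,|\,\cF_{\La_n})$. Since martingale increments are orthogonal, we can fix $n\in[L,2L]$ such that $\|G_{n+2}-G_n\|_2^2\le CL^{d+1}$.

\emph{Step 3: cutoff.} For a bond $b$ meeting $\La_n$ let $U_b=\La_n\cup\bar b\subset\La_{n+2}$ and $h_b=\mu(G''\,|\,\cF_{U_b})-G_n$. Then
\[
\nabla_bG_n=\mu(\nabla_bG'\,|\,\cF_{U_b})-\nabla_bh_b .
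\]
Therefore $F_L=G_n/|\La_n|$ satisfies $\dd F_L=\omega^L-\varphi^L$, where
\[
\omega^L_{b_i}=\frac1{|\La_n|}\sum_{b=b_i+x}\tau_{-x}\,\mu(\nabla_bG'\,|\,\cF_{U_b}),\qquad
\varphi^L_{b_i}=\frac1{|\La_n|}\sum_{b=b_i+x}\tau_{-x}\nabla_bh_b ,
\]
and the sums run over the translates of $b_i$ which meet $\La_n$. By \eqref{eq:mart} and \eqref{eq:trunc}, $\|\omega^L_b-\omega_b\|_{(b)}\to0$.

At most $CL^{d-1}$ of the functions $h_b$ are non-zero. For a family of bonds with pairwise disjoint sets $\bar b$, the $h_b$ are projections of $G_{n+2}-G_n$ on mutually orthogonal subspaces. The bonds split into a bounded number of such families, so $\sum_b\|h_b\|_2^2\le CL^{d+1}$. It follows that $\sum_b\|h_b\|_2\le CL^d$, and $\varphi^L$ is bounded in $L^2(\mu)$.

\emph{Step 4: conclusion.} Let $\varphi$ be a weak limit point of $\varphi^L$ in $L^2(\mu)$. Along a subsequence, $\dd F_L\to\omega-\varphi$ weakly in $L^1(\mu)$, and also weakly for $\langle\cdot,\cdot\rangle_c$. Condition \eqref{eq:closed} passes to weak limits, so $\varphi$ is closed. Let $p$ be the vector given by Varadhan's decomposition of $\varphi$. By \eqref{eq:pairings},
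\[
\langle\omega,\theta^i\rangle=\langle\varphi,\theta^i\rangle=\chi p_i .
\]
Both $\omega-\varphi$ and $\varphi-p\cdot\theta$ belong to the $\|\cdot\|_c$-closure of the exact forms, while $\omega$ is orthogonal to this closure. So $\omega=\Pi(p\cdot\theta)$, where $\Pi$ is the projection on its orthogonal complement for $\langle\cdot,\cdot\rangle_c$. The last identity in \eqref{eq:pairings} gives
\[
\langle\omega,\theta^i\rangle_c=\langle\Pi(p\cdot\theta),\Pi\theta^i\rangle_c=\chi D(\rho)p_i.\qedhere
\]
\end{proof}

\section{Fick's law for the conditioned process}\label{sec:cond}

We return to the torus and fix the mesoscopic scale
\[
\ell=\big\lceil e^{\sqrt{\log N}}\big\rceil .
\]
It is smaller than any power of $N$, and $\log^{10}\ell\ge\log^5N$. Good segments and the quantities $\tilde\cE_b$ are defined locally. So they make sense on $\bbT_N$, and Lemma \ref{lem:long} holds there for $m\le N/2$. Let $\cG$ be the set of configurations in which all segments are good, and let
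\[
\sigma=\inf\{t\ge0:\eta(t)\notin\cG\}.
\]
In a configuration of $\cG$ every cube of side at least $\ell$ has density in $I$, since disjoint segments cover at least half of it.

\subsection{Local entropies}

Let $\nu$ be a probability measure on $\{0,1\}^{\bbT_N}$, let $V\subset\bbT_N$ and $\rho\in I$. Write $f_V$ for the density of the marginal of $\nu$ on $V$ with respect to $\mu=\mu_\rho$, and set
\[
H_V(\nu|\rho)=\mu(f_V\log f_V),\qquad\cD_V(\nu)=\sum_{\bar b\subset V}\cE_b\big(\sqrt{f_V}\big).
\]
The quantities $\cE_b(\sqrt{f_V})$ do not depend on $\rho$. By convexity they increase with $V\supset\bar b$, and $H_V$ increases with $V$ too. Since $\mu$ is a product measure, for pairwise disjoint sets $W_i$ with union $W$ we have
\begin{equation}\label{eq:super}
\sum_i(H_{V\cup W_i}-H_V)\le H_{V\cup W}-H_V .
\end{equation}
Together with Pinsker's inequality this gives, for every local $F$,
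\begin{equation}\label{eq:pinsker}
\sum_{x:\ \tau_xF\text{ is }\cF_V\text{-measurable}}\big(\nu(\tau_xF)-\mu_\rho(F)\big)^2\le C_FH_V(\nu|\rho).
\end{equation}
Finally, let $\nu'$ be a product measure with densities $\rho_x\in(0,1)$, and let $H_V(\nu|\nu')$ be the relative entropy of the marginals on $V$. The entropy inequality for $\nu$ and $\nu'$, applied to the logarithm of the density of $\nu'$ on $V$, yields
\begin{equation}\label{eq:change}
H_V(\nu|\rho)\le2H_V(\nu|\nu')+C\sum_{x\in V}(\rho_x-\rho)^2 .
\end{equation}

The next statement is a logarithmic Sobolev inequality with diffusive constant for measures carried by $\cG$.

\begin{proposition}\label{prop:lsi}
Suppose that $\nu(\cG)=1$. Let $B_1,\dots,B_n$ be disjoint cubes of side $m\in[\ell,N/2]$ with union $V$. Let $Y=(\bar\eta_{B_i})_{i\le n}$ and $p_y=\nu(Y=y)$. There are numbers $h_y\ge0$ such that
\[
\sum_yp_yh_y\le Cm^2\,\cD_{V^{[\ell]}}(\nu)
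\]
and, for all $\rho\in I$ and all $y$ with $p_y>0$,
\[
H_V\big(\nu(\,\cdot\,|Y=y)\,\big|\,\rho\big)\le h_y+Cm^d\sum_{i=1}^n(y_i-\rho)^2+Cn\log N .
\]
\end{proposition}

\begin{proof}
Let $h_y$ be the entropy of the marginal of $\nu(\cdot|Y=y)$ on $V$, relative to the uniform measure on $\{Y=y\}$. The left side of the second inequality equals $h_y-\log\mu_\rho(Y=y)$. So this inequality follows from the binomial estimate
\[
\mu_\rho(\bar\eta_{B_i}=y_i)\ge\frac1{m^d+1}\exp\Big(-\frac{m^d(y_i-\rho)^2}{\rho(1-\rho)}\Big).
\]
If $p_y>0$ then all $y_i$ are in $I$. Tensorise the second inequality in \eqref{eq:BL} and average over $y$. With $g=\sqrt{f_{V^{[\ell]}}}$ we obtain
\[
\sum_yp_yh_y\le\frac C{m^d}\sum_i\sum_{x,x'\in B_i}\mu\big((\nabla_{xx'}\sqrt{f_V})^2\big)\le\frac C{m^d}\sum_i\sum_{x,x'\in B_i}\mu\big((\nabla_{xx'}g)^2\big).
\]
The function $g$ vanishes outside $\cR_{B_i}$. By symmetry, $\mu((\nabla_{xx'}g)^2)\le2\mu(\one_{\cR_{B_i}}(\nabla_{xx'}g)^2)$. We conclude by Lemma \ref{lem:long}.
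\end{proof}

\subsection{A Caccioppoli inequality}

Let $E$ be any event for the whole trajectory with $\bbP(E)>0$. Set
\[
\kappa(E)=\log\frac1{\bbP(E)},\qquad\nu^E_t=\bbP\big(\eta(t)\in\cdot\,\big|\,E\big).
\]
The curve $t\mapsto\nu_t=\nu_t^E$ is Lipschitz, because the total jump rate is bounded. We say that $E$ is \emph{good up to time $t$} if $E\subset\{\sigma>t\}$.

The conditioned process is not Markovian, and we control it through a single inequality. For $s\le t$ and every function $G_r(\eta)$ which is Lipschitz in $r$,
\begin{equation}\label{eq:star}
\nu_t(G_t)-\nu_s(G_s)\le\kappa(E)+\int_s^t\nu_r\Big(\partial_rG_r+\sum_bc_b\big(e^{\nabla_bG_r}-1\big)\Big)dr .
\end{equation}
Indeed, the exponential martingale
\[
Z=\exp\Big(G_t(\eta(t))-G_s(\eta(s))-\int_s^t\big(\partial_rG_r+e^{-G_r}\cL e^{G_r}\big)(\eta(r))\,dr\Big)
\]
has mean one, so $\bbE(\log Z\,|\,E)\le\log\bbE(Z\,|\,E)\le\kappa(E)$.

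Fix a centre $z\in\bbT_N$, which we omit from the notation. For $R\ge1$ let $w_n=w_n^R=(1-e^{-1/R})e^{-n/R}$, $n\ge0$, and
\[
\bH_R(\nu|\rho)=\sum_{n\ge0}w_nH_{z+\La_n}(\nu|\rho),\qquad\bD_R(\nu)=\sum_{n\ge0}w_n\cD_{z+\La_n}(\nu).
\]
Since $\sum_{n'\ge n}w_{n'}=e^{-n/R}$, we have
\begin{equation}\label{eq:box}
H_{z+\La_n}\le e^{n/R}\,\bH_R,\qquad\cD_{z+\La_n}\le e^{n/R}\,\bD_R .
\end{equation}

\begin{proposition}\label{prop:cacc}
There is a constant $R_*$ such that for every $A\ge1$, $R\ge R_*$ and $\rho\in I$, every event $E$, and all $0\le s\le t\le s+AR^2$,
\[
\bH_R(\nu_t^E|\rho)+\int_s^t\bD_R(\nu^E_r)\,dr\le C_A\big(\bH_R(\nu_s^E|\rho)+\kappa(E)\big).
\]
\end{proposition}

\begin{proof}
Inequality \eqref{eq:star} is linear in $\nu$, and it holds with $\kappa=0$ for the constant curve $\mu=\mu_\rho$. So it holds for $(1-\epsilon)\nu_r+\epsilon\mu$. Letting $\epsilon\to0$ at the end, we may assume that all densities are bounded away from zero.

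Take $z=0$, and write $f_n=f_{\La_n}$ and $H_n=H_{\La_n}$, all at time $r$. We apply \eqref{eq:star} to
\[
G_r=\frac14\sum_nw_n\log f_n .
\]
Then $\nu_r(G_r)=\frac14\bH_R$ and $\nu_r(\partial_rG_r)=0$. By Gronwall's lemma it is enough to prove that, at each time,
\begin{equation}\label{eq:goal}
\sum_b\nu\big(c_b(e^{\nabla_bG}-1)\big)\le-\frac18\bD_R+\frac C{R^2}\bH_R .
\end{equation}

Fix $b$ and let $\lambda_n=\nabla_b\log f_n$. Call $n$ \emph{inner} if $\bar b\subset\La_n$, and \emph{critical} if $b$ meets $\La_n$ but $n$ is not inner. For all other $n$ we have $\lambda_n=0$. There are at most two critical values, and $\bar b\subset\La_{n+2}$ for each of them. Write
\[
\nabla_bG=\sum_{n\text{ inner}}\frac{w_n}2\cdot\frac{\lambda_n}2+\sum_{n\text{ critical}}\frac{Rw_n}4\cdot\frac{\lambda_n}R .
\]
Since $Rw_n\le1$, the weights $w_n/2$ and $Rw_n/4$ have sum at most one. By convexity,
\begin{equation}\label{eq:convex}
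e^{\nabla_bG}-1\le\sum_{n\text{ inner}}\frac{w_n}2\big(e^{\lambda_n/2}-1\big)+\sum_{n\text{ critical}}\frac{w_n}4\,R\big(e^{\lambda_n/R}-1\big).
\end{equation}
For inner $n$ we have $\nu(c_b(e^{\lambda_n/2}-1))=-\frac12\cE_b(\sqrt{f_n})$. So the inner terms contribute $-\frac14\bD_R$ to the left side of \eqref{eq:goal}.

Let $n$ be critical. Set $\lambda=\lambda_n$, $g=\sqrt{f_n}$, $h=\sqrt{f_{\La_n\cup\bar b}}$ and $h^b(\eta)=h(\eta^b)$. Note that $h\le Cg$, because $\bar b$ has bounded size. Pairing $\eta$ with $\eta^b$, we find
\begin{align*}
\Gamma_{n,b}&:=R\,\nu\big(c_b(e^{\lambda/R}-1)\big)\\
&=R\,\mu\Big(c_b\one_{\{\lambda>0\}}\Big[h^2\big(e^{\lambda/R}+e^{-\lambda/R}-2\big)+\big(h^2-(h^b)^2\big)\big(1-e^{-\lambda/R}\big)\Big]\Big).
\end{align*}
For $\lambda>0$ and $R\ge2$,
\[
e^{\lambda/R}+e^{-\lambda/R}-2\le\frac4{R^2}\big(e^{\lambda/2}-1\big)^2,\qquad R\big(1-e^{-\lambda/R}\big)\le2\big(e^{\lambda/2}-1\big).
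\]
Moreover $g\,(e^{\lambda/2}-1)=\nabla_bg$ and $h^2-(h^b)^2\le2h|\nabla_bh|$. Hence
\[
\Gamma_{n,b}\le C\Big(R^{-1}\cE_b(g)+\sqrt{\cE_b(g)\cE_b(h)}\Big).
\]
Let $\Delta_{n,b}=H_{\La_n\cup\bar b}-H_n$. Relative entropy dominates the squared Hellinger distance, so $\|g-h\|_2^2\le\Delta_{n,b}$ and $\cE_b(g)\le2\cE_b(h)+8\Delta_{n,b}$. For $R\ge R_*$ we obtain
\[
\Gamma_{n,b}\le\frac R{10}\,\cE_b(h)+\frac CR\,\Delta_{n,b}.
\]
We multiply by $w_n/4$ and sum over $b$ and over the critical $n$. For $n'\ge n+2$ we have $\cE_b(h)\le\cE_b(\sqrt{f_{n'}})$, and $Rw_n\le2\sum_{n'\ge n+2}w_{n'}$. So the first terms contribute at most $\frac1{10}\bD_R$. Splitting the bonds into a bounded number of families with disjoint $\bar b$, we get from \eqref{eq:super} that $\sum_b\Delta_{n,b}\le C(H_{n+2}-H_n)$. So the second terms contribute at most
\[
\frac CR\sum_nw_n(H_{n+2}-H_n)\le\frac CR\big(e^{2/R}-1\big)\bH_R\le\frac C{R^2}\bH_R .
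\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{The limit equation at an arbitrary scale}

Fix $C_0,\Theta>0$. Consider a sequence of values of $N$ tending to infinity. For each of them let there be given a centre $z$, a scale $R\in[\ell^2,N]$, an amplitude $a\in(0,1]$, a density $\rho_N\in I$, a time $s\ge0$ and an event $E$. Assume that:
\begin{enumerate}[(H1)]
\item $\kappa(E)=o(a^2R^d)$;
\item $\bH_R(\nu_s^E|\rho_N)\le C_0a^2R^d$;
\item for every $\Theta'<\Theta$ and all large $N$, the event $E$ is good up to time $s+\Theta'R^2$.
\end{enumerate}
We regard configurations as periodic on $\bbZ^d$. For $t\ge0$, $\xi\in\bbR^d$ and a local function $F$ set
\[
[F](t,\xi)=\nu^E_{s+tR^2}\big(\tau_{z+\lfloor R\xi\rfloor}F\big),\qquad v^N=\frac{[\eta_0]-\rho_N}a .
\]

\begin{proposition}[Fick's law]\label{prop:fick}
Along a subsequence, $v^N(t)$ converges weakly in $L^2_{\rm loc}(\bbR^d)$, locally uniformly in $t\ge0$, to a weakly continuous curve $v(t)$. For $t\le1$, the norm of $v(t)$ in $L^2([-1,1]^d)$ is bounded by a constant depending only on $C_0$.

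Suppose moreover that there is a measurable $\bar\rho:(0,\Theta)\times\bbR^d\to I$ such that
\begin{equation}\label{eq:LE}
[F]\longrightarrow\mu_{\bar\rho}(F)\quad\text{in }L^1_{\rm loc}\big((0,\Theta)\times\bbR^d\big)\text{ for every local }F.
\end{equation}
Then on $(0,\Theta)\times\bbR^d$ we have $\nabla v\in L^{4/3}_{\rm loc}$, and $\partial_tv=\operatorname{div}(D(\bar\rho)\nabla v)$ in the sense of distributions.
\end{proposition}

\begin{proof}
By a diagonal argument it is enough to work in $U=(0,A)\times(-A,A)^d$ for a fixed $A\ge1$. Constants may depend on $A$ and $C_0$.

\emph{Step 1: a priori bounds.} Let $V=z+\La_{(A+1)R}$ and $\mu=\mu_{\rho_N}$. Write $\nu=\nu^E_{s+tR^2}$, and let $g=g_t=\sqrt{f_V}$ be the square root of its density on $V$. Proposition \ref{prop:cacc} and \eqref{eq:box} give
\begin{equation}\label{eq:apriori}
\sup_{t\le A}H_V(\nu|\rho_N)\le Ca^2R^d,\qquad\int_0^A\cD_V(\nu)\,dt\le Ca^2R^{d-2}.
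\end{equation}
Since $R\le N$, the sites $z+\lfloor R\xi\rfloor$, $\xi\in[-A,A]^d$, cover the torus at most a bounded number of times. By \eqref{eq:pinsker},
\begin{equation}\label{eq:L2}
\sup_{t\le A}\big\|[F](t)-\mu(F)\big\|_{L^2([-A,A]^d)}\le C_F\,a .
\end{equation}
In particular $v^N(t)$ is bounded in $L^2([-A,A]^d)$.

Let $F$ be $\cF_V$-measurable and $b^{[\ell]}\subset V$. The symmetry $\eta\mapsto\eta^b$ gives $\nu(\nabla_bF)=-\mu(g\,\nabla_bg\,\nabla_bF)$. Applying this identity to $c_bF$ and to $F$, and using H\"older's inequality, we get
\begin{align}
|\nu(c_b\nabla_bF)|&\le\cE_b(g)^{1/2}\,\nu\big((\nabla_bF)^2\big)^{1/2},\label{eq:h1}\\
|\nu(\nabla_bF)|&\le\tilde\cE_b(g)^{1/2}\,\nu\big(r_b^{2d+6}\big)^{1/4}\,\nu\big((\nabla_bF)^4\big)^{1/4}\qquad\text{if }\nu(\cG)=1.\label{eq:h2}
\end{align}
Fix a bond $b$ of $\bbZ^d$, and average over its translates by $z+\lfloor R\xi\rfloor$ and over $t$, with $(t,\xi)\in U$. By \eqref{eq:apriori} and \eqref{eq:weighted}, the averages of $\cE_b(g)$ and of $\tilde\cE_b(g)$ are at most $Ca^2/R^2$. At the times when $\nu(\cG)=1$, the spatial average of $\nu(r_b^{2d+6})$ is at most $C$, because all segments are regular. In particular, by \eqref{eq:h1} the rescaled currents
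\[
J_i^N=\frac Ra\big[c_{b_i}(\eta_0-\eta_{e_i})\big]=\frac Ra\big[c_{b_i}\nabla_{b_i}\eta_{e_i}\big]
\]
are bounded in $L^2(U)$. We may assume that they converge weakly, to $J_i$.

\emph{Step 2: the conditioning is negligible.} Let $F$ be local and $\bar F=F-\mu(F)$. Let $\phi(t,\xi)$ be smooth with spatial support in $(-A,A)^d$. For $0\le t_1<t_2\le A$ set
\[
\cQ=\int\phi\,[\bar F]\,d\xi\,\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\Big(\partial_t\phi\,[\bar F]+R^2\phi\,[\cL F]\Big)d\xi\,dt .
\]
We apply \eqref{eq:star} to
\[
G_{s+tR^2}=\lambda\gamma R^d\int\phi(t,\xi)\,\tau_{z+\lfloor R\xi\rfloor}\bar F\,d\xi,\qquad|\lambda|\le1,
\]
in two cases: $\gamma=a/R$ with $F$ arbitrary, and $\gamma=a$ with $F=\eta_0$. In both cases $|\nabla_bG|\le C_{F,\phi}|\lambda|a/R$, and $\nabla_bG\ne0$ for $O(R^d)$ bonds. Hence
\[
\lambda\gamma R^d\cQ\le\kappa(E)+C_{F,\phi}\lambda^2a^2R^d .
\]
We use both signs of $\lambda$, let $N\to\infty$ using (H1), and then let $\lambda\to0$. This shows that $\gamma a^{-2}\cQ\to0$, uniformly in $t_1,t_2$.

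In the first case, \eqref{eq:L2} shows that the terms containing $[\bar F]$ contribute $O(1/R)$ to $\gamma a^{-2}\cQ$. Therefore
\begin{equation}\label{eq:harmonic}
\frac Ra\int_U\phi\,[\cL F]\longrightarrow0 .
\end{equation}
In the second case, a summation by parts gives
\[
\int\phi\,v^Nd\xi\,\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi\,v^N+\nabla\phi\cdot J^N\big)d\xi\,dt\longrightarrow0 .
\]
For $\phi$ independent of $t$ it follows that $|\int\phi\,(v^N(t_2)-v^N(t_1))|\le C_\phi|t_2-t_1|^{1/2}+o(1)$. The Arzel\`a-Ascoli argument now proves the first part of the proposition, and we also obtain
\begin{equation}\label{eq:conservation}
\partial_tv+\operatorname{div}J=0 .
\end{equation}

\emph{Step 3: the limit form.} Assume \eqref{eq:LE}. Let $U'=U\cap\{t<\Theta\}$, and let $\mathfrak m$ be the measure $dt\,d\xi\,\mu_{\bar\rho(t,\xi)}(d\eta)$ on $U'\times\{0,1\}^{\bbZ^d}$. A \emph{test function} $\Psi$ is a finite sum of products $\phi(t,\xi)F(\eta)$, with $\phi\in C_c^\infty(U')$ and $F$ local. We extend the bracket linearly by $[\phi F]=\phi[F]$, and we define
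\[
\Omega_b^N(\Psi)=\frac Ra\int_{U'}[\nabla_b\Psi].
\]
By (H3), Step 1 and H\"older's inequality, for large $N$,
\begin{equation}\label{eq:Omega}
|\Omega_b^N(\Psi)|\le C\Big(\int_{U'}\big[(\nabla_b\Psi)^4\big]\Big)^{1/4},\qquad|\Omega_b^N(c_b\Psi)|\le C\Big(\int_{U'}\big[(\nabla_b\Psi)^2\big]\Big)^{1/2},
\end{equation}
with $C$ independent of $\Psi$. In particular $|\Omega_b^N(\Psi)|\le C\|\Psi\|_\infty$. So, along a further subsequence, $\Omega_b^N(\Psi)$ converges for all $b$ and $\Psi$. By \eqref{eq:LE}, the limits of the right sides in \eqref{eq:Omega} are at most $C\|\Psi\|_{L^4(\mathfrak m)}$ and $C\|\Psi\|_{L^2(\mathfrak m)}$. By duality there are functions $\omega_b$ such that
\[
\lim_N\Omega^N_b(\Psi)=\mathfrak m(\omega_b\Psi),\qquad\omega_b\in L^{4/3}(\mathfrak m),\qquad c_b\,\omega_b\in L^2(\mathfrak m).
\]

We check that for almost every $(t,\xi)$ the family $\omega(t,\xi,\cdot)$ satisfies the assumptions of Proposition \ref{prop:forms} at density $\bar\rho(t,\xi)$. Each of them amounts to countably many linear identities, so it is enough to test against $\phi\in C_c^\infty(U')$.
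\begin{itemize}
\item We have $\Omega^N_{b+x}(\phi\,\tau_xF)=\Omega_b^N(\phi(\cdot,\cdot-x/R)F)=\Omega_b^N(\phi F)+O(1/R)$. Hence $\omega_{b+x}=\tau_x\omega_b$.
\item For a loop as in \eqref{eq:closed}, the sum $\sum_j\nabla_{\beta_j}\one_{\zeta_{j-1}}=\sum_j(\one_{\zeta_j}-\one_{\zeta_{j-1}})$ vanishes. Hence $\omega$ is closed.
\item We have $\cL F=\sum_b\nabla_b(c_bF)$, where $b$ runs over the bonds which meet the support of $F$. So \eqref{eq:harmonic} gives $\sum_b\mu_{\bar\rho}(c_b\omega_bF)=0$. By antisymmetry and translation invariance this sum equals $-\frac12\langle\omega,\dd F\rangle_c$.
\end{itemize}

\emph{Step 4: identification.} We have $\int\phi J_i^N=\Omega^N_{b_i}(\phi\,c_{b_i}\eta_{e_i})$, and
\[
\Omega_{b_i}^N(\phi\,\eta_{e_i})=\int\phi\,R\big(v^N(t,\xi)-v^N(t,\xi+e_i/R)\big)\longrightarrow\int v\,\partial_i\phi .
\]
Using antisymmetry again, we conclude that
\[
J_i=\mu_{\bar\rho}(c_{b_i}\omega_{b_i}\eta_{e_i})=-\tfrac12\langle\omega,\theta^i\rangle_c,\qquad
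-\partial_iv=\mu_{\bar\rho}(\omega_{b_i}\eta_{e_i})=-\tfrac12\langle\omega,\theta^i\rangle .
\]
Thus $\nabla v\in L^{4/3}(U')$, and Proposition \ref{prop:forms} gives $J=-D(\bar\rho)\nabla v$. Together with \eqref{eq:conservation} this completes the proof.
\end{proof}

\subsection{Hydrodynamics up to the first bad time}

We first apply Proposition \ref{prop:fick} at the macroscopic scale.

\begin{proposition}\label{prop:macro}
Along a sequence $N\to\infty$, let $t_N\le TN^2$ satisfy $t_N/N^2\to\Theta>0$. Let $E=E_N$ be good up to time $t_N$, with $\kappa(E)=o(N^d)$. Then for every $\beta>0$,
\[
\sup_{t\le t_N}\max_B\Big|\nu_t^E(\bar\eta_B)-\frac1{|B|}\sum_{x\in B}u(t/N^2,x/N)\Big|\longrightarrow0,
\]
where $B$ runs over the cubes of side at least $\beta N$.
\end{proposition}

\begin{proof}
Let $\pi(\psi)=N^{-d}\sum_x\psi(x/N)\eta_x$. By approximation it is enough to show that, for each Lipschitz function $\psi$, the difference $\nu^E_t(\pi(\psi))-\int\psi\,u(t/N^2)$ tends to zero uniformly in $t\le t_N$. Suppose not. After possibly changing the sign of $\psi$, this difference exceeds some $\eps>0$ at times $s_N\le t_N$, along a subsequence.

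We first make the macroscopic profile deterministic. Partition the torus into at most $(2\log N)^d$ boxes with sides at most $N/\log N$. Record the number of particles in each box at all multiples of $N/\log N$ in $[0,TN^2]$. This splits $E$ into at most $M=\exp(CN\log^{d+2}N)$ events, and $\log M=o(N^d)$ because $d\ge2$. Those whose conditional probability given $E$ is below $1/(NM)$ have total conditional probability at most $1/N$. So one of them, say $E'$, has $\kappa(E')=o(N^d)$ and
\begin{equation}\label{eq:deviation}
\nu^{E'}_{s_N}(\pi(\psi))-\int\psi\,u(s_N/N^2)\ge\eps/2 .
\end{equation}
Outside an event of probability $e^{-N^d}$, which is negligible under $\bbP(\cdot|E')$, there are at most $2dN^{d+1}/\log N$ jumps between consecutive recording times. For Lipschitz $\psi'$, each jump changes $\pi(\psi')$ by $O(N^{-d-1})$. Hence the variance of $\pi(\psi')$ under $\nu_t=\nu_t^{E'}$ tends to zero, uniformly in $t\le TN^2$. The same is then true for the density of a macroscopic cube.

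Apply Proposition \ref{prop:fick} to $E'$, with $z=0$, $s=0$, $R=N$, $a=1$ and $\rho_N=1/2$. Let $\bar\rho=v+1/2$, which is periodic and takes values in $I$ for $t<\Theta$. We verify \eqref{eq:LE}. Fix $n\ge2$, and cover all but a vanishing fraction of the torus by a grid of $n^d$ disjoint cubes $B$ of side $m=\lfloor N/n\rfloor$. Let $\rho_B=\nu_t(\bar\eta_B)$. For $t\le t_N$, Proposition \ref{prop:lsi} applied to each cube and the convexity of entropy give
\[
\sum_BH_B(\nu_t|\rho_B)\le\sum_B\Big(Cm^2\cD_{B^{[\ell]}}(\nu_t)+Cm^d\operatorname{Var}_{\nu_t}(\bar\eta_B)+C\log N\Big)\le Cm^2\cD_{\bbT_N}(\nu_t)+o(N^d).
\]
By Proposition \ref{prop:cacc}, $\int_0^{TN^2}\cD_{\bbT_N}(\nu_t)\,dt\le CN^d$. So \eqref{eq:pinsker} yields
\[
\limsup_N\int_0^\Theta\!\!\int_{\bbT^d}\big([F]-\mu_{\bar\rho_n}(F)\big)^2\le\frac{C_F}{n^2},
\]
where $\bar\rho_n(t)$ is obtained by averaging $\bar\rho(t)$ on the cubes of the grid of mesh $1/n$. Letting $n\to\infty$ we get \eqref{eq:LE}.

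Consequently $\partial_t\bar\rho=\operatorname{div}(D(\bar\rho)\nabla\bar\rho)=\Delta\Phi(\bar\rho)$ on $(0,\Theta)\times\bbT^d$. The last equality is the chain rule for a Lipschitz function of a Sobolev function. Also $\bar\rho(0)=u_0$, because macroscopic deviations of the initial profile have probability $e^{-cN^d}$ while $\kappa(E')=o(N^d)$. By weak continuity $\bar\rho$ is a weak solution of \eqref{eq:pde} on $[0,\Theta]$, so $\bar\rho=u$ there. This contradicts \eqref{eq:deviation}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a centre $z\in\bbT_N$ and a time $t_*\in[0,TN^2]$. All statements below are uniform in $z$ and $t_*$. We call an event $E$ \emph{admissible} if it is good up to time $t_*$ and $\kappa(E)\le\log^3N$. The quantity that we follow through the scales is
\[
X(E,R,\rho)=\sup\big\{\bH_R(\nu_t^E|\rho):\ (t_*-R^2)_+\le t\le t_*\big\}.
\]
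The proof has three steps. Lemma \ref{lem:zoom} bounds $X$ at a smaller scale in terms of the mean density profile only. Propositions \ref{prop:decay} and \ref{prop:local} iterate this bound, using Fick's law to control the profile. In Section \ref{sec:end} we deduce that sufficiently rare local events do not occur.

\subsection{Passing to a smaller scale}

\begin{lemma}\label{lem:zoom}
There are constants $C$ and $K_0$ such that the following holds for every $K\ge K_0$ and all $N$ large enough, depending on $K$. Let $R\in[\ell^2,N]$ and $r=R/K$, with $2r^2\le t_*$. Let $E$ be admissible, let $\rho\in I$, and suppose that
\[
\max\big(X(E,R,\rho),\,\log^4N\big)\le a^2R^d .
\]
Then there are an event $E'\subset E$, a time $s\in[t_*-2r^2,t_*-r^2]$, and at most $C_K$ cubes $B_i\subset z+\La_{Cr\log K}$ of side $\lfloor K^{-d}r\rfloor$, such that
\[
\kappa(E')\le\kappa(E)+C_K\log N,\qquad X(E',R,\rho)\le Ca^2R^d,
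\]
and for every $\rho'\in I$,
\begin{equation}\label{eq:zoom}
X(E',r,\rho')\le Cr^d\Big(\frac{a^2+(\rho-\rho')^2}{K^2}+(\log K)^d\max_i\big(\nu_s^{E'}(\bar\eta_{B_i})-\rho'\big)^2\Big).
\end{equation}
Here $C_K$ may depend on $K$, but $C$ does not.
\end{lemma}

\begin{proof}
Let $h=a^2R^d$ and $s_0=(t_*-R^2)_+$. By Proposition \ref{prop:cacc}, $\int_{s_0}^{t_*}\bD_R(\nu_t^E)\,dt\le Ch$. So there is $s\in[t_*-2r^2,t_*-r^2]$ with $\bD_R(\nu_s^E)\le Ch/r^2$.

Let $A=(2d+6)\log K$, and take $K_0$ so large that $2Ar\le R/4$. Cover $z+\La_{Ar}$ by at most $C_K$ disjoint cubes $B_i\subset z+\La_{2Ar}$ of side $m=\lfloor K^{-d}r\rfloor\ge\ell$, and let $V$ be their union. Apply Proposition \ref{prop:lsi} to $\nu_s^E$, and set $E_y=E\cap\{Y(\eta(s))=y\}$. We have
\begin{gather*}
\sum_yp_yh_y\le Cm^2h/r^2\le CK^{-d-2}h,\qquad\sum_yp_y\log\frac1{p_y}\le C_K\log N,\\
\sum_yp_y\,\bH_R(\nu_{s_0}^{E_y}|\rho)\le\bH_R(\nu^E_{s_0}|\rho)+\sum_yp_y\log\frac1{p_y}\le2h .
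\end{gather*}
The first bound uses \eqref{eq:box} and $d\ge2$. The second holds because $Y$ takes at most $N^{C_K}$ values. The third is the standard bound for the relative entropy of the components of a mixture.

By Markov's inequality there is a value $y$ for which each of $h_y$, $\log(1/p_y)$ and $\bH_R(\nu_{s_0}^{E_y}|\rho)$ is at most four times the bound on its average. Take $E'=E_y$. The bound on $\kappa(E')$ holds by construction. The bound on $X(E',R,\rho)$ follows from Proposition \ref{prop:cacc}. Moreover $\nu_s^{E'}(\bar\eta_{B_i})=y_i$.

To prove \eqref{eq:zoom}, we split the sum defining $\bH_r(\nu_s^{E'}|\rho')$ at $n=Ar$. The terms with $n\le Ar$ contribute at most
\[
H_V(\nu_s^{E'}|\rho')\le CK^{-d-2}h+C(Ar)^d\max_i(y_i-\rho')^2+C_K\log N .
\]
For $n>Ar$ we have $w_n^r\le Ke^{-A/2}w_n^R=K^{-d-2}w_n^R$. By \eqref{eq:change}, these terms contribute at most
\[
K^{-d-2}\,\bH_R(\nu_s^{E'}|\rho')\le CK^{-d-2}\big(h+R^d(\rho-\rho')^2\big).
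\]
Finally we apply Proposition \ref{prop:cacc} at scale $r$ on $[s,t_*]$. Since $h\ge\log^4N$, we have $\kappa(E')+C_K\log N\le K^{-d-2}h$ for large $N$, and \eqref{eq:zoom} follows.
\end{proof}

\subsection{Decay of the local entropy}

\begin{proposition}\label{prop:decay}
There are constants $K\ge2$, $C_1$, $C_2$ and $a_*\in(0,1]$ such that the following holds for all large $N$. Let $\ell^2\le R\le\min(N,\sqrt{t_*})$, $\rho\in[3\delta,1-3\delta]$ and $a\le a_*$. Let $E$ be admissible, and suppose that
\[
\max\big(X(E,R,\rho),\,\log^4N\big)\le a^2R^d .
\]
Then there are $E'\subset E$ and $\rho'\in I$ such that
\[
\kappa(E')\le\kappa(E)+C_2\log N,\qquad|\rho'-\rho|\le C_1a,\qquad X(E',R/K,\rho')\le(a/2)^2(R/K)^d .
\]
\end{proposition}

\begin{proof}
The constants $C_1$ and $K$ are determined below, independently of the data, and $C_2$ is the constant $C_K$ of Lemma \ref{lem:zoom}. If the statement fails for every $a_*$, there is a sequence of counterexamples with $N\to\infty$, $a\to0$ and $\rho\to\bar\rho$. Let $E'$, $s$ and $B_i$ be given by Lemma \ref{lem:zoom}.

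Proposition \ref{prop:fick} applies to $E'$ with initial time $t_*-R^2$, with $\Theta=1$, and with a constant $C_0$ which does not depend on $K$. Since $a\to0$, the bound \eqref{eq:L2} gives \eqref{eq:LE} with the constant density $\bar\rho$. So the limit $v$ solves the heat equation
\[
\partial_tv=D(\bar\rho)\Delta v\quad\text{on }(0,1)\times\bbR^d,\qquad c\le D(\bar\rho)\le1,
\]
and $\sup_{t\le1}\|v(t)\|_{L^2([-1,1]^d)}\le C$. By interior regularity there is $C_1$, independent of $K$ and of the sequence, such that
\[
|v|+|\nabla v|\le C_1\qquad\text{on }[\tfrac12,1)\times[-\tfrac12,\tfrac12]^d .
\]

Pass to a subsequence along which the number of cubes is constant, the rescaled cubes $(B_i-z)/R$ converge, and the rescaled time $(s-t_*+R^2)/R^2$ converges to some $\bar s\in[1-2K^{-2},1-K^{-2}]$. Set $\rho'=\rho+a\,v(\bar s,0)$. Then $a^{-1}(\nu_s^{E'}(\bar\eta_{B_i})-\rho')$ converges to the average of $v(\bar s,\cdot)-v(\bar s,0)$ over a cube within distance $CK^{-1}\log K$ of the origin. By \eqref{eq:zoom}, for large $N$,
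\[
X(E',R/K,\rho')\le C\,\frac{(\log K)^{d+2}}{K^2}\,a^2(R/K)^d,
\]
where $C$ depends neither on $K$ nor on the sequence. We choose $K$ so that the prefactor is at most $1/4$, and we reach a contradiction.
\end{proof}

\begin{proposition}\label{prop:local}
For every $\eps\in(0,\delta)$ the following holds for all large $N$. Let $E$ be good up to time $t_*$, with $\kappa(E)\le\log^2N$. Then there are an admissible event $E'\subset E$, a scale $R\ge\ell^2$ and a density $\rho'$ such that
\[
|\rho'-u(t_*/N^2,z/N)|\le\eps,\qquad X(E',R,\rho')\le\log^4N .
\]
\end{proposition}

\begin{proof}
It is enough to prove this along any sequence of data for which $t_*/N^2$ has a limit $\Theta\in[0,T]$. Let $u_*=u(t_*/N^2,z/N)$. We first look for a starting point for the iteration. By this we mean $E_0\subset E$, $R_0$, $\rho_0$ and $a_0$ such that, for large $N$,
\begin{equation}\label{eq:start}
\begin{gathered}
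\kappa(E_0)\le2\log^2N,\qquad\ell^2\le R_0\le\min(N,\sqrt{t_*}),\qquad|\rho_0-u_*|\le\eps/2,\\
X(E_0,R_0,\rho_0)\le a_0^2R_0^d,\qquad a_0\le\min\Big(a_*,\ \frac{\eps}{4C_1},\ C'(R_0/N)^\alpha\Big),
\end{gathered}
\end{equation}
where $C'$ does not depend on $N$.

\emph{The case $\Theta>0$.} We have $X(E,N,1/2)\le N^d$. Apply Lemma \ref{lem:zoom} with $R=N$, $a=1$, $\rho=1/2$ and a large ratio $K'$ in place of $K$. Call $E_0$ the resulting event, and set $R_0=N/K'$ and $\rho_0=u_*$. By Proposition \ref{prop:macro} and the H\"older continuity of $u$,
\[
\limsup_N\max_i\big|\nu_s^{E_0}(\bar\eta_{B_i})-u_*\big|\le C(\log K'/K')^\alpha .
\]
So \eqref{eq:zoom} gives $X(E_0,R_0,\rho_0)\le a_0^2R_0^d$, with $a_0^2=C(\log K')^{d+2}(K')^{-2\alpha}$. For $K'$ large enough, \eqref{eq:start} holds with $C'=(K')^\alpha$.

\emph{The case $\Theta=0$.} Take $E_0=E$, $R_0=\max(\sqrt{t_*},\ell^2)$ and $\rho_0=u_0(z/N)$. The measure $\nu_0^E$ has density at most $e^{\kappa(E)}$ with respect to the initial product measure. By \eqref{eq:change}, and by Proposition \ref{prop:cacc} on $[0,t_*]$,
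\[
X(E,R_0,\rho_0)\le C\log^2N+CR_0^d(R_0/N)^{2\alpha}.
\]
Note that $|\rho_0-u_*|\to0$. If the left side is at most $\log^4N$, the proposition holds with $E$, $R_0$ and $\rho_0$. Otherwise the second term on the right dominates and exceeds one. Then $R_0\ge N^c$, so $R_0=\sqrt{t_*}$. In this case \eqref{eq:start} holds with $a_0=C'(R_0/N)^\alpha$, which tends to zero.

\emph{The iteration.} Let $R_j=K^{-j}R_0$ and $a_j=2^{-j}a_0$. With $\gamma=\min(\alpha,\log2/\log K)$ we have $a_j\le C'(R_j/N)^\gamma$. Let $J$ be the first index for which $a_J^2R_J^d<\log^4N$. For $j<J$ and $N$ large we have $R_j^d(R_j/N)^{2\gamma}\ge1$, that is
\[
R_j\ge N^{2\gamma/(d+2\gamma)}\ge K\ell^2 .
\]
In particular $J\le C\log N$ and $R_J\ge\ell^2$. We apply Proposition \ref{prop:decay} for $j=0,\dots,J-1$. This produces events $E_0\supset E_1\supset\dots\supset E_J$ and densities $\rho_j$ with $X(E_j,R_j,\rho_j)\le a_j^2R_j^d$. The assumptions remain valid at each step, because
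\[
\kappa(E_j)\le C\log^2N\le\log^3N,\qquad|\rho_j-u_*|\le\eps/2+2C_1a_0\le\eps<\delta .
\]
We take $E'=E_J$, $R=R_J$ and $\rho'=\rho_J$.
\end{proof}

\subsection{Completing the proof}\label{sec:end}

Let $\epsilon_N=N^{-d}$. The next statement says that a local event which is rare enough at equilibrium is also rare for the process, up to the first bad time.

\begin{proposition}\label{prop:rare}
For every $\eps\in(0,\delta)$ the following holds for all large $N$, all $z\in\bbT_N$ and all $t_*\le TN^2$. Let $\cA$ be a set of configurations depending only on $z+\La_{2\ell}$, such that
\[
\mu_\rho(\cA)\le\exp(-\log^{9/2}N)\qquad\text{whenever }|\rho-u(t_*/N^2,z/N)|\le\eps .
\]
Then
\[
\bbP\big(\sigma>t_*\text{ and }\eta(t)\in\cA\text{ for some }t\in[t_*,t_*+\epsilon_N]\big)\le e^{d-\log^2N}.
\]
\end{proposition}

\begin{proof}
The total jump rate is at most $dN^d$. By the strong Markov property, after entering $\cA$ the process stays still for a time $\epsilon_N$ with probability at least $e^{-d}$. So it is enough to show that
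\[
E=\{\sigma>t_*,\ \eta(t_*+\epsilon_N)\in\cA\}
\]
has probability less than $e^{-\log^2N}$. Suppose not, and let $E'$, $R$ and $\rho'$ be given by Proposition \ref{prop:local}. The measure $\nu=\nu^{E'}_{t_*+\epsilon_N}$ is carried by $\cA$. We use \eqref{eq:box}, and then Proposition \ref{prop:cacc} on $[t_*,t_*+\epsilon_N]$, which does not require the configuration to be good. This gives
\[
\log^{9/2}N\le\log\frac1{\mu_{\rho'}(\cA)}\le H_{z+\La_{2\ell}}(\nu|\rho')\le C\,\bH_R(\nu|\rho')\le C\log^4N,
\]
which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_*$ run over the multiples of $\epsilon_N$ in $[0,TN^2]$. There are at most $N^C$ pairs $(z,t_*)$.

We first bound $\bbP(\sigma\le TN^2)$. Let $\cA_z$ be the event that some segment containing $z$ is bad. It depends only on $z+\La_{2\ell}$. By Lemma \ref{lem:segment} and the choice of $\ell$,
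\[
\mu_\rho(\cA_z)\le C\exp(-c\log^5N)\qquad\text{for }\rho\in[3\delta,1-3\delta].
\]
On $z+\La_{2\ell}$ the initial law has density at most $(1+C(\ell/N)^\alpha)^{C\ell^d}\le2$ with respect to $\mu_{u_0(z/N)}$. Hence $\bbP(\sigma=0)\le CN^d\exp(-c\log^5N)$. If $0<\sigma\le TN^2$, then there is a pair $(z,t_*)$ with $t_*<\sigma\le t_*+\epsilon_N$ and $\eta(\sigma)\in\cA_z$. By Proposition \ref{prop:rare},
\begin{equation}\label{eq:nojam}
\bbP(\sigma\le TN^2)\le N^Ce^{-\log^2N}.
\end{equation}

Now fix $F$ and $\eps$. Choose $\eps'\in(0,\delta)$ such that $|\mu_\rho(F)-\mu_{\rho'}(F)|\le\eps/4$ whenever $|\rho-\rho'|\le\eps'$. For a pair $(z,t_*)$ let $u_*=u(t_*/N^2,z/N)$ and
\[
\cA=\Big\{\Big|\frac1{|\La_{m_N}|}\sum_{x\in z+\La_{m_N}}\tau_xF-\mu_{u_*}(F)\Big|>\eps/2\Big\}.
\]
For large $N$ this event depends only on $z+\La_{2\ell}$. For $|\rho-u_*|\le\eps'$, the bounded differences inequality gives $\mu_\rho(\cA)\le2\exp(-c_{F,\eps}\,m_N^d)$, and $m_N^d\ge\log^6N$. So Proposition \ref{prop:rare} applies, with $\eps'$ in place of $\eps$. We sum over $(z,t_*)$ and use \eqref{eq:nojam} and the continuity of $u$. The probability in \eqref{eq:main} is then at most $N^Ce^{-\log^2N}\le e^{-\frac12\log^2N}$.

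The last statement of the theorem follows from \eqref{eq:main} with $F=\eta_0$.
\end{proof}

\section{Concluding remarks and further questions}\label{sec:concl}

The combinatorics of the KA model enters the proof only through Proposition \ref{prop:cost}. Everywhere else we used only that the constraint is local, has the symmetries of the lattice, and does not depend on the two sites being exchanged. For another KCLG with these properties, the hydrodynamic limit is therefore reduced to an equilibrium estimate on the cost of one exchange. It would be interesting to know which models satisfy such an estimate throughout their ergodic phase. In one dimension the ergodic models have recently been classified in \cite{Sh26}, where the positivity of $D$ in the whole ergodic phase is stated as a conjecture.

We used the H\"older continuity of $u_0$ to start the iteration at times much shorter than $N^2$. We expect the hydrodynamic limit to hold also for discontinuous profiles bounded away from $0$ and $1$, but our argument does not cover the initial layer in that case. Since the proof is based on compactness, it gives no rate of convergence to $u$. One may ask whether the quantitative theory of \cite{FGW} extends to the KA rates. Finally, for the model of \cite{MST} with boundary sources at different densities, a boundary version of Proposition \ref{prop:decay} would be a natural first step towards Fick's law in the stationary state.

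\end{document}
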